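# Gorenstein domains with non-unimodal h-vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hibi and Stanley conjectured in 1989 that every standard graded Gorenstein domain has a unimodal h-vector. We disprove this over every field. Over infinite fields there are counterexamples among the coordinate rings of smooth projective varieties of every positive dimension. More strongly, the differences $h_i-h_{i-1}$ for $3\le i\le s/2$, where $s$ is the socle degree, can be any prescribed integers, and valleys can be arbitrarily deep. The least socle degree of a counterexample is six. It follows that the Lefschetz conjecture of Adiprasito, Papadakis and Petrotou for reduced Gorenstein rings is false.

## 1. Introduction

Let $R$ be a standard graded Cohen–Macaulay algebra of dimension $d$ over a field $k$. Write $H_R(n)=\dim_kR_n$ and
$$\sum_n H_R(n)t^n=\frac{h_0+h_1t+\dots+h_st^s}{(1-t)^d},\qquad h_s\neq0 .$$
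The *h-vector* $(h_0,\dots,h_s)$ is the Hilbert function of every Artinian reduction of $R$ by linear forms. We call $s=s(R)$ the *socle degree*. The $a$-invariant is $a(R)=s-d$. If $R$ is Gorenstein, then $h_i=h_{s-i}$.

**Conjecture A** (Hibi [Hi, Conj. 1.5], Stanley [St2, Conj. 4(a)]). *Every standard graded Gorenstein domain has a unimodal h-vector.*

**Conjecture B** (Adiprasito–Papadakis–Petrotou [APP1, Conj. 1.1]). *The generic Artinian reduction of a reduced standard graded Gorenstein ring has the strong Lefschetz property.*

Conjecture B is the stated ultimate goal of [APP1], and it implies Conjecture A. Migliore and Nagel had asked for its weak Lefschetz version, which would have classified the Hilbert functions of reduced arithmetically Gorenstein schemes [MN, Rem. 11.1].

### Previous results

Unimodality is known for the following standard graded Gorenstein rings:

- those of codimension at most three [St1];
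- face rings of spheres [Ad, PP];
- normal affine semigroup rings [APPS, APP2], following [BR];
- F-pure rings of characteristic two [HM, Thm. B] (see also [AKOPP]).

The known non-unimodal examples each miss a hypothesis of Conjecture A. Stanley's example $(1,13,12,13,1)$ [St1] and Boij's examples with many valleys [Bo] are not reduced. The Gorenstein domains of Mustață–Payne [MP] and Conca–Singh–Varbaro [CSV] are not standard graded. Ferroni's non-unimodal standard graded domains [Fe] are not Gorenstein, although he also disproves log-concavity in the Gorenstein case. Conjecture A is recorded as open in November 2026 in [HM].

### New results

A *smooth Gorenstein cone* will mean a standard graded Gorenstein $k$-algebra $R$ of dimension at least two such that $\operatorname{Proj}R$ is smooth over $k$. By Serre's criterion it is a normal domain, and it stays one after any field extension.

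**Theorem 1.** *Let $k$ be an infinite field.*

1. *For all $d\ge2$ and $s\ge 2d+4$ there is a smooth Gorenstein cone of dimension $d$ and socle degree $s$ whose h-vector is not unimodal. For example, a general curve of type $(6,6,6,42)$ in $\mathbb P(1,1,1,1,1,7)$, embedded by $\mathcal O(8)$, is smooth and arithmetically Gorenstein with h-vector*
$$(1,\ 453,\ 1768,\ 1975,\ 1974,\ 1975,\ 1768,\ 453,\ 1).$$
2. *For every $s\ge8$ and all integers $\gamma_4,\dots,\gamma_{\lfloor s/2\rfloor}$ there is a two-dimensional smooth Gorenstein cone of socle degree $s$ with $h_i-h_{i-1}=\gamma_i$ for $4\le i\le s/2$.*

If singular curves are allowed, we obtain the optimal range of indices.

**Theorem 2.** *Let $k$ be any field, let $s\ge6$, and let $\gamma_3,\dots,\gamma_{\lfloor s/2\rfloor}$ be arbitrary integers. There is a projective monomial curve over $k$ whose coordinate ring is Gorenstein of socle degree $s$ and satisfies*
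$$h_i-h_{i-1}=\gamma_i\qquad(3\le i\le s/2).$$

The differences for $i=1,2$ are always nonnegative (Proposition 10). So Conjecture A holds in socle degree $s$ if and only if $s\le5$.

Unimodality does not even hold up to a constant factor.

**Theorem 3.** *For every field $k$ and every $C>0$ there is a standard graded Gorenstein affine semigroup ring over $k$ with indices $i<j\le s/2$ such that $h_i=h_{s-i}>C\,h_j$.*

**Corollary 4.** *Conjectures A and B are false over every field. There are standard graded Gorenstein domains none of whose Artinian reductions, over any extension field, has the weak Lefschetz property. In particular, the question of Migliore and Nagel has a negative answer, even for smooth irreducible curves.*

*Proof.* Let $\ell$ be a weak Lefschetz element of a standard graded Artinian algebra $A$. If $h_i<h_{i-1}$, then $A/\ell A$ vanishes in degree $i$, and hence in all higher degrees. So $h_i\ge h_{i+1}\ge\cdots$, and the h-vector is unimodal. Now apply Theorems 1 and 2. ∎

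### Method

Stanley's Artinian example adds a Hilbert function to its reverse by means of a trivial extension, which has nilpotents. We use the same symmetrization, but obtain it inside a domain. We construct finite covers whose h-vectors have a long constant plateau, to which a sequence and its reverse are added. Covers are also used in [CSV]. The point here is to arrange generation in degree one.

Section 2 proves Theorem 1. Sections 3–5 prove Theorems 2 and 3 and are independent of Section 2. No computer calculation is needed.

### Standard facts used

**(F1)** A standard graded Cohen–Macaulay domain with symmetric h-vector is Gorenstein [St1, Thm. 4.4].

**(F2)** If $S$ is a positively graded Cohen–Macaulay algebra, then its Veronese subring $S^{(r)}=\bigoplus_n S_{nr}$ is Cohen–Macaulay with canonical module $(\omega_S)^{(r)}$ [GW, §3.1].

**(F3)** If $T$ is standard graded Gorenstein of dimension $d$ with Hilbert polynomial $P$, then
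$$H_T(m)=P(m)+(-1)^dH_T(a(T)-m)\qquad(m\in\mathbb Z).$$
This is Serre's formula combined with local duality [BH, §4.4].

**(F4)** If $A$ is a graded Cohen–Macaulay domain and $I$ is a proper homogeneous ideal isomorphic to a shift of $\omega_A$, then $A/I$ is Gorenstein of dimension $\dim A-1$ [BH, Prop. 3.3.18].

## 2. Smooth counterexamples

**Lemma 5 (folding).** *Let $k$ be infinite, and let $T$ be a smooth Gorenstein cone of dimension $d$. Let $s\ge d+2$ satisfy $s(T)\ge 2s-d-1$. Then there are a smooth Gorenstein cone $R$ of dimension $d$ and socle degree $s$, and a constant $c$, such that*
$$h_n(R)=c+h_n(T)+h_{s-n}(T)\qquad(d+1\le n\le s-d-1).$$

*Proof.* Put $D=s-d$ and $r=a(T)-D+1$. The hypotheses say that $r\ge D\ge2$. Adjoin a variable $y$ of degree $r-1$, choose a general $G\in T[y]$ of degree $D(r-1)$, and set
$$S=T[y]/(G),\qquad R=S^{(r)}.$$
We may take $G$ monic of degree $D$ in $y$. Then $S=\bigoplus_{j=0}^{D-1}Ty^j$.

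*Smoothness.* The ring $T[y]^{(r-1)}=T^{(r-1)}[y]$ defines the projective cone over the $(r-1)$-uple embedding of $\operatorname{Proj}T$. The form $G$ cuts out a general hypersurface section of degree $D$, which misses the vertex. By Bertini's theorem, $\operatorname{Proj}R=\operatorname{Proj}S$ is smooth.

*The Gorenstein property.* The ring $S$ is Gorenstein with
$$a(S)=a(T)+(D-1)(r-1)=Dr.$$
By (F2), $R$ is Cohen–Macaulay and $\omega_R\cong R(D)$.

*Generation in degree one.* We have $R_n=\bigoplus_{j=0}^{D-1}T_{(n-j)r+j}\,y^j$. Since $j<r$, the summands with $j>n$ vanish. For $j\le n$,
$$T_{(n-j)r+j}\,y^j=(T_r)^{n-j}(T_1y)^j\subseteq (R_1)^n.$$
So $R$ is standard graded, and its socle degree is $D+d=s$.

*The h-vector.* For $1\le n\le D-1$, putting $i=n-j$ gives
$$H_R(n)=\sum_{i=0}^nH_T\bigl(n+i(r-1)\bigr).\tag{1}$$
Apply (F3) to the terms with $i\ge1$. For $i=1$ the correction term is $(-1)^dH_T(D-n)$. For $i\ge2$ it vanishes, because $n+i(r-1)\ge 2r>a(T)$. Hence
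$$H_R(n)=Q(n)+H_T(n)+(-1)^dH_T(D-n),$$
where $Q(n)=\sum_{i=1}^nP(n+i(r-1))$ is a polynomial in $n$ of degree at most $d$.

For $d+1\le n\le D-1$, substitute this into
$$h_n(R)=\sum_{i=0}^d(-1)^i\binom diH_R(n-i).$$
The three terms contribute a constant, $h_n(T)$, and $h_{D+d-n}(T)$, respectively. ∎

### Proof of Theorem 1(1)

Put $D=s-d\ge d+4$. Let $T$ be the quotient of a polynomial ring in $d+3$ variables by three general forms of degree $D$. It is a smooth Gorenstein cone with $s(T)=3D-3\ge 2s-d-1$, and $h_n(T)=\binom{n+2}2$ for $0\le n<D$. Lemma 5 gives
$$h_n(R)=c+\binom{n+2}2+\binom{s-n+2}2\qquad(d+1\le n\le s-d-1).$$
This is a symmetric, strictly convex sequence with at least three terms. So the h-vector of $R$ is not unimodal.

For $d=2$ and $s=8$ we have $D=6$, $a(T)=13$ and $r=8$. This is the curve in the statement. Here $H_T(m)=\binom{m+4}{4}$ for $0\le m\le5$, and
$$H_T(m)=216m-1404+H_T(13-m).$$
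Formula (1) gives
$$H_R(0),\dots,H_R(5)=1,\ 455,\ 2677,\ 6874,\ 13045,\ 21191.$$
The second differences are $1,453,1768,1975,1974,1975$, and symmetry gives the rest. ∎

### Proof of Theorem 1(2)

We fold repeatedly, starting from a curve on a determinantal surface.

*The surface.* Put $\gamma(t)=\sum_{4\le n\le s/2}\gamma_nt^n$, and set $\gamma_n=0$ for all other $n$. Allowing repetition and cancellation, write
$$(1-t)^2\gamma(t)=1-\sum_{i=0}^et^{\alpha_i}+\sum_{j=1}^et^{\beta_j}$$
with $e\ge1$ and nonnegative exponents. Differentiating at $t=1$ gives $\sum\alpha_i=\sum\beta_j$. For large $N$ put
$$a_i=\alpha_i+eNs,\qquad b_j=\beta_j+(e+1)Ns.$$
Then $\sum a_i=\sum b_j$, and $b_j>a_i$ for all $i,j$.

Let $Y\subset\mathbb P^4$ be defined by the maximal minors of a general $(e+1)\times e$ matrix of forms of degrees $b_j-a_i$. Forms of positive degree have arbitrary 1-jets at any given point. At such a point, corank at least two is a condition of codimension at least 6 on the matrix. Corank one with failure of transversality has codimension $2+3$. Both numbers exceed $\dim\mathbb P^4$, so $Y$ is a smooth surface.

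By the Hilbert–Burch theorem, the coordinate ring $A$ of $Y$ is Cohen–Macaulay, hence a normal domain. Its h-polynomial is
$$g(t)=\sum_n g_nt^n=\frac{1-\sum t^{a_i}+\sum t^{b_j}}{(1-t)^2}.$$
Since $t^s-1$ divides $(1-t)^2(g-\gamma)$, the polynomial $1+t+\dots+t^{s-1}$ divides $g-\gamma$. So there is a constant $c'$ with
$$\sum_{i\ge0}g_{is+n}=\gamma_n+c'\qquad(0\le n<s).\tag{2}$$

*The curve.* Choose a power of two $M$ with $Ms>\deg g$. For $m\gg0$, a general section of $\omega_Y^{-1}(m)$ has smooth zero scheme and embeds $\omega_A(-m)$ in $A$. By (F4), the quotient $T$ is a two-dimensional smooth Gorenstein cone.

Take $m$ so large that $T_n=A_n$ for $n\le2Ms$. In this range $h_n(T)=g_0+\dots+g_n>0$. In particular, $s(T)\ge2Ms$.

*Folding.* Apply Lemma 5 successively with target socle degrees $Ms,\ Ms/2,\dots,s$. By induction, the ring with socle degree $s'$ has
$$h_n=\text{const}+\sum_{0\le i<Ms/s'}\bigl(h_{is'+n}(T)+h_{is'+s'-n}(T)\bigr)\qquad(3\le n\le s'-3).$$
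For the last ring and $4\le n\le s/2$, equation (2) now gives
$$h_n-h_{n-1}=\sum_{i=0}^{M-1}\bigl(g_{is+n}-g_{is+s+1-n}\bigr)=\gamma_n-\gamma_{s+1-n}=\gamma_n .\qquad∎$$

## 3. Gorenstein semigroup rings from sumsets

Fix $\sigma\ge3$ and put $D=\sigma+1$. In this section intervals are intervals of integers, and $\mathbb N$ contains $0$.

For a finite subset $U$ of an abelian group, $jU$ denotes the $j$-fold sumset, with $0U=\{0\}$. Suppose $0\in U$. We call a finite, possibly empty, set $X$ *saturated for $U$* if, for every element $x$ of the group,
$$x+U\subseteq X+jU\ \Longrightarrow\ x\in X+(j-1)U\qquad(1\le j\le\sigma).$$

The input of the construction is:

- finite sets $U,Z\subset\mathbb N$ with $0\in U$, such that $\{0\}$ and $Z$ are saturated for $U$;
- an integer $w\ge D$ with $\sigma U\cup(Z+\sigma U)\subseteq[0,w]$.

Put
$$l=\max U,\qquad F=20w+1,\qquad E=2F-\sigma l.$$
Since $\sigma l\le w$, we have $E\ge39w+2$. For $0\le j\le\sigma$ put $u_j=|jU|$, $z_j=|Z+jU|$, and
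$$\chi_j=jl-F+2(u_j-u_{\sigma-j})+z_j-z_{\sigma-j},$$
$$p_j(t)=Et+\chi_j\,t(1-t)+(1-t)^2(u_j+u_{\sigma-j}t).$$

**Proposition 6.** *The polynomials $p_j$ have nonnegative coefficients. For every field $k$ and every integer $1\le b\le D/2$ there is a standard graded Gorenstein affine semigroup ring over $k$, of dimension $2b$ and socle degree $\sigma+3b$, with h-polynomial*
$$h(t)=\sum_{j=0}^\sigma t^j\,p_j(t)^b.$$
*For $b=1$ it is the coordinate ring of a projective monomial curve.*

For $b=1$ the curve is a cyclic cover of a rational curve with two cusps, built from the powers of a fractional ideal. We first describe these powers at the two cusps.

### 3.1 The local data

Put $V=l-U$ and $X=\{0\}\cup(7w+Z)$. For $0\le j\le\sigma$ let
$$P_j=X+jU\subseteq[0,w]\cup[7w,8w],\qquad Q_j=jV\subseteq[0,w].$$
A translate of $U$ cannot meet both $[0,w]$ and $[7w,8w]$, so $X$ is saturated for $U$. The substitution $x\mapsto(j-1)l-x$ shows that $\{0\}$ is saturated for $V$. Define
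$$I_j=P_j\cup\{\alpha>10w: F-\alpha\notin P_{\sigma-j}\},$$
$$J_j=Q_j\cup\{\beta>10w:F-\beta\notin Q_{\sigma-j}\}.$$
These are subsets of $\mathbb N$ containing every integer greater than $F$.

**Lemma 7.** *The following statements hold, as do their analogues with $J,V$ in place of $I,U$.*

(a) *For $\alpha\in\mathbb Z$, we have $\alpha\in I_j$ if and only if $F-\alpha\notin I_{\sigma-j}$.*

(b) *$I_j+U=I_{j+1}$ for $0\le j<\sigma$.*

(c) *$I_0+I_0=I_0$.*

*Proof.* (a) Exactly one of $\alpha$ and $F-\alpha$ exceeds $10w$. The claim then follows from the definition.

(b) We have $P_j+U=P_{j+1}$. Let $\alpha\in I_j$ with $\alpha>10w$, and let $u\in U$. If $F-\alpha-u\in P_{\sigma-j-1}$, then $F-\alpha\in P_{\sigma-j}$, which is false. So $\alpha+u\in I_{j+1}$.

Conversely, let $\alpha\in I_{j+1}\setminus I_j$ with $\alpha>10w$. Then $x=F-\alpha$ lies in $P_{\sigma-j}\setminus P_{\sigma-j-1}$. By saturation there is $u\in U$ with $x+u\notin P_{\sigma-j}$. Since $x+u\le9w$, we have $\alpha-u>10w$. So $\alpha-u\in I_j$.

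(c) We have $0\in I_0$. Let $\alpha,\alpha'\in I_0$ be nonzero. There are three cases.

- If both exceed $10w$, their sum exceeds $F$.
- If both lie in $7w+Z$, then $F-\alpha-\alpha'\in[4w+1,6w+1]$, which is disjoint from $P_\sigma$.
- If $\alpha\in7w+Z$ and $\alpha'>10w$, then $F-\alpha-\alpha'\le3w$. If this number were in $P_\sigma$, it would be in $\sigma U$. Then $F-\alpha'\in\alpha+\sigma U\subseteq P_\sigma$, contradicting $\alpha'\in I_0$.

In each case $\alpha+\alpha'\in I_0$. The proofs for $J$ are the same, and only the first case of (c) occurs. ∎

### 3.2 The graded modules

For $n\in\mathbb Z$ and $0\le j\le\sigma$ put
$$\Lambda_{j,n}=\{(\alpha,\beta)\in I_j\times J_j:\ \alpha+\beta=nE+jl\}.$$
Let $A=\Lambda_{0,1}$ and $\tilde U=\{(u,l-u):u\in U\}$. Let $M_j\subseteq k[x,y]$ be the graded vector space whose degree $n$ part is spanned by the monomials $x^\alpha y^\beta$ with $(\alpha,\beta)\in\Lambda_{j,n}$.

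**Lemma 8.**

(a) *$\Lambda_{j,n}$ is empty for $n<0$, and equals $nA+j\tilde U$ for $n\ge0$.*

(b) *$M_j$ is a finitely generated free $k[x^E,y^E]$-module with Hilbert series $p_j(t)/(1-t)^2$.*

*Proof.* (a) The cases $n\le0$ follow from $jl\le w$. The inclusion $\supseteq$ follows from Lemma 7(b),(c).

For the reverse inclusion we need an observation. Suppose $\alpha+\beta=E+jl$. Then $(F-\alpha)+(F-\beta)=(\sigma-j)l$, so
$$F-\alpha\in(\sigma-j)U\iff F-\beta\in(\sigma-j)V.$$
Together with Lemma 7(a), this gives two implications for such a pair.

(i) If $\alpha\in I_j$ and $\beta>10w$, then $\beta\in J_j$.

(ii) If $\beta\in J_j$ and $\alpha>14w$, then $\alpha\in I_j$.

In (ii) we use that $F-\alpha<7w$, so that $F-\alpha$ can lie in $P_{\sigma-j}$ only if it lies in $(\sigma-j)U$.

*Reduction to $j=0$.* Let $n\ge1$ and $(\alpha,\beta)\in\Lambda_{j+1,n}$. We find $u\in U$ with $(\alpha-u,\ \beta-l+u)\in\Lambda_{j,n}$.

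If $\alpha>F+l$, use Lemma 7(b) to choose $u$ with $\beta-l+u\in J_j$. Then $\alpha-u>F$, so $\alpha-u\in I_j$.

If $\alpha\le F+l$, choose $u$ with $\alpha-u\in I_j$. Then $\beta-l+u\ge nE-F-l$. For $n\ge2$ this exceeds $F$. For $n=1$ it exceeds $10w$, and (i) applies.

*The case $j=0$, $n\ge2$.* Let $A'\subseteq[0,E]$ be the set of first coordinates of $A$. It contains $0$ and $E$. By (i) it also contains
$$B_1=[10w+1,\,12w],\quad B_2=[13w+2,\,19w],\quad B_3=[20w+2,\,E-10w-1].$$
The sums $2B_1,\ B_1+B_2,\ 2B_2,\ B_2+B_3,\ 2B_3$ are, in order,
$$[20w+2,24w],\quad [23w+3,31w],\quad [26w+4,38w],$$
$$[33w+4,E+9w-1],\quad [40w+4,2E-20w-2].$$
As $w\ge4$, they cover $[F+1,\,2E-F-1]$, which has more than $38w$ elements. Consecutive elements of $A'$ differ by at most $10w+1$. By induction,
$$nA'\supseteq[F+1,\ nE-F-1]\qquad(n\ge2).$$

So every $(\alpha,\beta)\in\Lambda_{0,n}$ with $\alpha,\beta>F$ lies in $nA$. If $\alpha\le F$, then $(\alpha,E-\alpha)\in A$ by (i), and we add $n-1$ copies of $(0,E)$. If $\beta\le F$, then $(E-\beta,\beta)\in A$ by (ii), and we add $n-1$ copies of $(E,0)$.

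(b) Since $E>F$, the sets $I_j$ and $J_j$ are stable under adding $E$. Thus $\bigcup_n\Lambda_{j,n}$ is a disjoint union of $E$ translates of $(E\mathbb N)^2$, one for each residue of $\alpha$ modulo $E$. This proves freeness.

To count, put $N=nE+jl$ and consider the sum over integer pairs
$$\Sigma=\sum_{\alpha+\beta=N}\bigl(\mathbf 1_{I_j}(\alpha)+\mathbf 1_{J_j}(\beta)-1\bigr),$$
which has finitely many nonzero terms. The terms equal to $1$ are indexed by $\Lambda_{j,n}$. By Lemma 7(a), the map $(\alpha,\beta)\mapsto(F-\alpha,F-\beta)$ matches the terms equal to $-1$ with $\Lambda_{\sigma-j,1-n}$.

If $I_j$ and $J_j$ were both replaced by the set of integers greater than $10w$, the sum would be $N-F$. Restoring them adds $|P_j|-|P_{\sigma-j}|+|Q_j|-|Q_{\sigma-j}|$. Hence
$$|\Lambda_{j,n}|-|\Lambda_{\sigma-j,1-n}|=\Sigma=nE+\chi_j.$$
It follows that
$$|\Lambda_{j,0}|=u_j,\qquad|\Lambda_{j,1}|=E+\chi_j+u_{\sigma-j},\qquad|\Lambda_{j,n}|=nE+\chi_j\quad(n\ge2).$$
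The generating function of these numbers is $p_j(t)/(1-t)^2$. ∎

### 3.3 Proof of Proposition 6

By Lemma 8(b), $p_j$ counts the elements of a homogeneous basis of $M_j$. So its coefficients are nonnegative.

Write $D=d_1+\dots+d_b$ with all $d_i\ge2$. Choose $q\equiv1\pmod D$ with $F<q\le F+D$, and put $q_i=d_iE-Dl-q$. Since $Dl\le2w$ and $q\le21w+1$, we have $q_i>F$. In the polynomial ring $k[x_i^{1/D},y_i^{1/D}:1\le i\le b]$ put
$$\zeta=\prod_{i=1}^b x_i^{q/D}y_i^{q_i/D},\qquad N_j=M_j^{\otimes b},\qquad R=\bigoplus_{j=0}^\sigma N_j\,\zeta^j.$$
Here the $i$-th tensor factor uses the variables $x_i,y_i$. The sum is direct, because the exponents of $x_1$ in the $j$-th summand lie in $j/D+\mathbb Z$. Give $(N_j)_n\zeta^j$ degree $n+j$.

We check that $R$ is a graded ring. If $j+j'\le\sigma$, then Lemma 8(a) gives
$$\Lambda_{j,n}+\Lambda_{j',n'}\subseteq\Lambda_{j+j',\,n+n'}.$$
If $j+j'\ge D$, then
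$$\Lambda_{j,n}+\Lambda_{j',n'}+(q,q_i)\subseteq\Lambda_{j+j'-D,\ n+n'+d_i},$$
because both coordinates exceed $F$ and their sum is correct. As $\sum d_i=D$, multiplication preserves $R$ and respects the grading.

So $R$ is a domain spanned by monomials. By Lemma 8(a) it is generated by $(N_0)_1$ and $(N_1)_0\zeta$, so it is standard graded. By Lemma 8(b) it is finite and free over the polynomial ring in the $2b$ degree-one elements $x_i^E,y_i^E$. Therefore it is Cohen–Macaulay, with h-polynomial $h(t)=\sum_j t^jp_j(t)^b$.

From $\chi_j+\chi_{\sigma-j}=-E$ we get $t^3p_j(1/t)=p_{\sigma-j}(t)$. Hence $t^{\sigma+3b}h(1/t)=h(t)$. So $R$ has socle degree $\sigma+3b$, and it is Gorenstein by (F1).

For $b=1$, all the generators are monomials of the same degree $DE$ in $x_1^{1/D}$ and $y_1^{1/D}$. So $R$ is the coordinate ring of a projective monomial curve. ∎

## 4. Prescribing the h-vector

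Let $U_0=\{0,e_1,e_2,e_3\}\subset\mathbb Z^3$. Call a finite set $Z\subset\mathbb Z^3$ *flat* if the coordinate sum is constant on it. For a flat set put
$$\mu_j(Z)=|Z+j\{e_1,e_2,e_3\}|.$$
Sorting by coordinate sum gives $|Z+jU_0|=\mu_0+\dots+\mu_j$.

Every flat set, including $\{0\}$, is saturated for $U_0$. Indeed, if $x$ and $x+e_1$ both lie in $Z+jU_0$, then $x$ does not have the largest coordinate sum in that set. So $x\in Z+(j-1)U_0$.

**Lemma 9.** *For all integers $\nu_0,\dots,\nu_\sigma$ there is a flat set $Z$ such that $\mu_j(Z)-\nu_j$ is an affine function of $j$ for $0\le j\le\sigma$.*

*Proof.* Put
$$\delta(Z)=(\mu_j-2\mu_{j-1}+\mu_{j-2})_{2\le j\le\sigma}\in\mathbb Z^{\sigma-1}.$$
We must show that $\delta$ is surjective. Its image is closed under addition: translate two flat sets far apart in a common plane and take their union.

Let $\mathfrak a\subseteq k[x_1,x_2,x_3]$ be a monomial ideal generated in degrees at most $c$, with Hilbert series $K(t)/(1-t)^3$. Let $Z$ be the set of exponents of its monomials of degree $c$. Then $\mu_j(Z)=\dim\mathfrak a_{c+j}$. So $\delta(Z)_j$ is the sum of the coefficients of $K$ in degrees at most $c+j$.

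For $2\le i\le D$ let $\theta_i\in\mathbb Z^{\sigma-1}$ be the indicator vector of the condition $j\ge i$. Note that $\theta_D=0$. We obtain the following vectors.

| $\mathfrak a$ | $K(t)$ | $c$ | $\delta(Z)$ |
|---|---|---|---|
| $(1)$ | $1$ | $0$ | $\theta_2$ |
| $(x_1^i,x_2^i)$ | $2t^i-t^{2i}$ | $i$ | $2\theta_2-\theta_i$ |
| $(x_1^D,x_2^D,x_3^D)^2$ | $6t^{2D}-8t^{3D}+3t^{4D}$ | $4D-i$ | $-2\theta_2+3\theta_i$ |

The first row, and the third row with $i=D$, show that the image contains $\mathbb Z\theta_2$. It therefore contains $-\theta_i$ and $3\theta_i$, and hence $\mathbb Z\theta_i$, for every $i$. The vectors $\theta_2,\dots,\theta_\sigma$ form a basis of $\mathbb Z^{\sigma-1}$. ∎

### Proof of Theorem 2

Put $\sigma=s-3$. Let $Z_0$ be any flat set, translated into $\mathbb N^3$. For large $N$ the homomorphism
$$\pi(x)=x_1+Nx_2+N^2x_3$$
is injective on $(\{0\}\cup Z_0)+(\sigma+1)U_0$. Put $U=\pi(U_0)$ and $Z=\pi(Z_0)$.

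Saturation is preserved. If $x+U\subseteq Z+jU$, then $x=\pi(\tilde x)$ for some $\tilde x\in Z_0+jU_0$. Injectivity gives $\tilde x+U_0\subseteq Z_0+jU_0$, so $x\in Z+(j-1)U$. The same argument applies to $\{0\}$.

Apply Proposition 6 with $b=1$ and any sufficiently large $w$. We get a Gorenstein monomial curve of socle degree $s$. Here $u_j=\binom{j+3}3$ and $z_j-z_{j-1}=\mu_j(Z_0)$.

For $2\le n\le s-2$, the coefficient of $t^n$ in $\sum t^jp_j(t)$ is $E+\chi_{n-1}-\chi_{n-2}$ plus terms involving only the $u_j$. Thus
$$h_n=E+l+\kappa_n+\mu_{n-1}(Z_0)+\mu_{s-n-1}(Z_0),\tag{3}$$
where the integer $\kappa_n$ depends only on $n$ and $s$.

It remains to choose $Z_0$. Put $m=\lfloor s/2\rfloor$, and for $2\le n\le m$ put
$$\tau_n=\sum_{i=3}^n\gamma_i-\kappa_n,\qquad \nu_{n-1}=\tau_n-\tau_m.$$
Set all other $\nu_j$ equal to $0$. Then $\nu_j=0$ for $j\ge m-1$, so $\nu_{s-n-1}=0$ for $2\le n\le m$.

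Take $Z_0$ from Lemma 9. The affine function in that lemma contributes only a constant to (3), because $(n-1)+(s-n-1)$ does not depend on $n$. Hence
$$h_n=\text{const}+\sum_{i=3}^n\gamma_i\qquad(2\le n\le m).\qquad∎$$

**Example.** Take $\sigma=3$, $U=\{0,1,4,16\}$, $Z=\{65i:0\le i\le33\}$ and $w=2193$. Saturation is checked by adding $16$. We have $(u_j)=(1,4,10,20)$, $z_j=34u_j$ and $E=87674$. Proposition 6 gives, over every field, a Gorenstein monomial curve with h-vector
$$(1,\ 43151,\ 88131,\ 88130,\ 88131,\ 43151,\ 1).$$

### Sharpness

The next statement is known in characteristic zero; see [St3]. We include a proof valid over every field.

It uses the linear Kneser theorem ([HLX] for separable extensions, [BSZ] in general). Let $W$ be a nonzero finite-dimensional $k$-subspace of a field $L\supseteq k$. Let $W^2$ be the span of the products of two elements of $W$, and let $K=\{\lambda\in L:\lambda W^2\subseteq W^2\}$. Then $K$ is a field and
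$$\dim_k W^2\ge2\dim_k W-\dim_k K.$$

**Proposition 10.** *A standard graded Gorenstein domain with $s\ge3$ satisfies $h_0\le h_1\le h_2$. Consequently, every standard graded Gorenstein domain with $s\le5$ has a unimodal h-vector.*

*Proof.* The first inequality is trivial. For the second we reduce to dimension one.

Suppose $\dim R\ge2$. Let $x_1,\dots,x_e$ be a basis of $R_1$, and let $\ell=\sum t_ix_i$ with new variables $t_i$. Since $R/(x_1)$ has positive depth, $x_1,\ell$ is a regular sequence on $R[t_1,\dots,t_e]$. By homogeneity, so is $\ell,x_1$. Hence $R[t_1,\dots,t_e]/(\ell)$ embeds in its localization $R_{x_1}[t_2,\dots,t_e]$ and is a domain. Passing to $k(t_1,\dots,t_e)$ gives a Gorenstein domain of smaller dimension with the same h-vector.

So assume $\dim R=1$. Choose $0\ne x\in R_1$ and put $W_n=x^{-n}R_n$. Then $\dim W_n=h_0+\dots+h_n$, and $L=\bigcup W_n=W_s$ is a field. The stabilizer $K$ of $W_2=W_1^2$ also stabilizes $W_{s-1}=W_2W_{s-3}$. So $L/W_{s-1}$ is a $K$-vector space of $k$-dimension $h_s=1$, which forces $K=k$. Kneser's inequality now reads $1+h_1+h_2\ge2(1+h_1)-1$. ∎

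## 5. Deep valleys: proof of Theorem 3

Let $\sigma=3b$, with $b\to\infty$. Take $Z=\emptyset$ and
$$U=\Bigl\{\sum_{i=0}^{57}\varepsilon_i(\sigma+2)^i:\ \varepsilon_i\in\{0,1\}\Bigr\},\qquad w=\sigma l .$$
The number of digits is chosen so that the derivative $\varphi'$ below vanishes at $0$.

For $j\le\sigma+1$, the set $jU$ consists of the nonnegative integers less than $(\sigma+2)^{58}$ whose digits in base $\sigma+2$ are all at most $j$. So $u_j=(j+1)^{58}$. For $1\le j\le\sigma$, an element of $jU\setminus(j-1)U$ has a digit equal to $j$, and increasing that digit by one takes it out of $jU$. So $\{0\}$ is saturated.

Proposition 6 gives a Gorenstein affine semigroup ring of socle degree $s=2\sigma$ with $h(t)=\sum_j t^jp_j(t)^b$. We have $w\sim\sigma^{58}$ and $E=39w+2$. With $x=j/\sigma$ it follows that
$$\frac{\chi_j}{E}=\frac{x-20+2x^{58}-2(1-x)^{58}}{39}+o(1),$$
uniformly in $j$.

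Since $p_j(1)=E$ and $p_j'(1)=E-\chi_j$, the polynomial $p_j/E$ is the generating function of a probability distribution on $\{0,1,2,3\}$ with mean $1-\chi_j/E$.

Let $\xi$ be a random variable taking the value $n$ with probability $h_n/h(1)$. We can sample $\xi$ by choosing $j\in\{0,\dots,\sigma\}$ uniformly and adding to it $b$ independent samples from $p_j/E$. Conditionally on $j$, the variance of $\xi/\sigma$ is at most $9b/\sigma^2$, which tends to $0$. Its conditional mean is $\varphi(j/\sigma)+o(1)$, where
$$\varphi(x)=\frac{59+116x-2x^{58}+2(1-x)^{58}}{117}.$$
By Chebyshev's inequality, $\xi/\sigma$ converges in distribution to $\varphi(\eta)$, with $\eta$ uniform on the real interval $[0,1]$.

Now
$$\varphi'(x)=\tfrac{116}{117}\bigl(1-x^{57}-(1-x)^{57}\bigr).$$
So $\varphi$ is strictly increasing on $[0,1]$, and the limit distribution has no atoms. Also $\varphi'(0)=0$ and $\varphi(1/2)=1$.

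Fix $0<\varepsilon<1/4$. Divide the average of $h_n$ over $\varphi(0)\le n/\sigma\le\varphi(\varepsilon)$ by the average of $h_n$ over $\varphi(1/4)\le n/\sigma\le1$. As $b\to\infty$, this ratio tends to
$$\frac{\varepsilon}{\varphi(\varepsilon)-\varphi(0)}\cdot\frac{1-\varphi(1/4)}{1/4}.$$
Because $\varphi'(0)=0$, this limit exceeds $C$ when $\varepsilon$ is small. For such $\varepsilon$ and large $b$, some $i$ in the first range and some $j$ in the second satisfy $h_i>Ch_j$. They also satisfy $i<j\le\sigma=s/2$. ∎

## 6. Remaining questions

The non-unimodal semigroup rings above are not normal, by [APPS, APP2]. So normality cannot be dropped from that theorem. Our normal counterexamples have socle degree at least eight, and we do not know whether normal ones exist in socle degree six or seven. Our constructions also do not decide unimodality for Koszul Gorenstein domains, or for Gorenstein rings with rational singularities in characteristic zero.
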